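\documentclass[10pt]{article}
\usepackage[margin=0.9in]{geometry}
\usepackage{amsmath, amssymb, amsthm}

\newtheorem{Theorem}{Theorem}
\newtheorem{Lemma}{Lemma}
\newtheorem{Proposition}{Proposition}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathcal P}
\newcommand{\CC}{\mathcal C}
\newcommand{\FF}{\mathcal F}

\begin{document}

\title{A quasi-polynomial bound for few-distance sets in Minkowski spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that a set with at most $k\ge 2$ distinct distances in a $d$-dimensional normed space has at most $k^{O(d\log k)}$ points, where the implied constant is absolute. Swanepoel conjectured in 1999 that the maximum is $(k+1)^d$, and the best published bound with an exponent linear in $d$ was his $2^{kd}$. We do not settle the conjecture, but we reach it up to a logarithmic factor in the exponent. If each range $[r,2r]$ contains only boundedly many of the distances, the bound improves to $k^{O(d)}$.
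\end{abstract}

\section{Introduction}\label{sec:intro}

How many points can a set have if only $k$ different distances occur in it? This form of the distinct distances problem of Erd\H{o}s~\cite{Erd} has been studied both in fixed dimension and as the dimension grows. In Euclidean $d$-space, the polynomial method gives the upper bound $\binom{d+k}{k}$, due to Bannai, Bannai and Stanton~\cite{BBS} and to Blokhuis~\cite{Blo}. We study the question for an arbitrary norm, where no such algebraic structure is available.

A \emph{Minkowski space} is $\R^d$ equipped with a norm $\|\cdot\|$. A subset $S$ is a \emph{$k$-distance set} if $\|x-y\|$ takes at most $k$ values over distinct $x,y\in S$. Let $f(d,k)$ be the largest size of a $k$-distance set in any $d$-dimensional Minkowski space. The grid $\{0,1,\dots,k\}^d$ with the maximum norm shows that $f(d,k)\ge (k+1)^d$. All logarithms below are to base $2$.

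Petty~\cite{Pet}, using a theorem of Danzer and Gr\"unbaum~\cite{DG}, proved that $f(d,1)=2^d$. Swanepoel~\cite{Swa99} conjectured that $f(d,k)=(k+1)^d$ for all $d$ and $k$. He verified this bound in the plane and for norms whose unit ball is a parallelotope, and showed in general that
\begin{equation}\label{eq:swa}
f(d,k)\le 2^{kd}
\end{equation}
and $f(d,k)\le (k+1)^{(11^d-9^d)/2}$. Polyanskii~\cite{Pol}, sharpening a result of Nasz\'odi, Pach and Swanepoel~\cite{NPS} on arrangements of homothets, improved the second estimate to $k^{O(3^dd)}$ for $k\ge 2$. See the survey~\cite{Swa18} for more background. Thus one known bound is exponential in $k$, and the other is doubly exponential in $d$. Our main result avoids both losses.

\begin{Theorem}\label{th:main}
For all $d,k\ge1$, we have $f(d,k)\le (k+1)^{375\,d\log (k+1)}$. Consequently, any $n\ge2$ points in a $d$-dimensional Minkowski space determine at least $2^{c\sqrt{(\log n)/d}}-1$ distinct distances, where $c=1/\sqrt{375}$.
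\end{Theorem}

In particular, the growth constant $\sup_d f(d,k)^{1/d}$, previously known to lie between $k+1$ and $2^k$, is at most $2^{O(\log^2(k+1))}$. Theorem~\ref{th:main} improves on all the bounds above unless $k$ is at most an absolute constant or is doubly exponential in $d$. We have not tried to optimise the constant $375$.

If the largest and the smallest distance have ratio $\lambda$, then a volume argument gives $|S|\le(1+\lambda)^d$, see~\cite{Swa99}. The difficulty is therefore in sets whose distances are spread over many scales. Our second result shows that the number of scales alone is harmless: the extra logarithm depends only on how many distances share a scale.

\begin{Theorem}\label{th:local}
Let $k\ge16$ and $1\le s\le k$. Let $S$ be a $k$-distance set in a $d$-dimensional Minkowski space such that, for every $r>0$, at most $s$ of its distances lie in $[r,2r]$. Then $|S|\le k^{300\,d\log(2s)}$.
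\end{Theorem}

\noindent{\bf Paper outline.} In Section~\ref{sec:proof}, we derive both theorems from a statement about sets whose distances are only approximately prescribed, and then prove that statement. Section~\ref{sec:conc} explains where the remaining logarithm comes from and lists some open problems.

\section{Nearly $k$-distance sets -- Proof of Theorems~\ref{th:main} and~\ref{th:local}}\label{sec:proof}

\subsection{Notation and preliminaries}

Fix a norm $\|\cdot\|$ on $\R^d$, and write $[L]=\{1,\dots,L\}$. A set is \emph{$\delta$-separated} if its distinct points are at distance at least $\delta$. Comparing volumes shows that
\begin{equation}\label{eq:vol}
\text{a $\delta$-separated subset of a ball of radius $R$ has at most $(1+2R/\delta)^d$ points.}
\end{equation}

Our argument does not need distances to be exactly equal. It applies to separated sets whose distances lie in a few short intervals, a setting studied in Euclidean space by Erd\H{o}s, Makai and Pach~\cite{EMP} and by Frankl and Kupavskii~\cite{FK}.

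\begin{Theorem}\label{th:strong}
Let $k\ge16$ and $1\le s\le k$. Let $S\subset\R^d$ be a finite $1$-separated set whose non-zero distances are covered by at most $k$ closed intervals $I_1,I_2,\dots$, each of length at most $1$. Suppose that for every $r>0$, at most $s$ of these intervals are contained in $[r,2r]$. Then $|S|\le k^{300\,d\log(2s)}$.
\end{Theorem}

To deduce Theorem~\ref{th:local}, scale any finite subset of $S$ so that it becomes $1$-separated, and use one-point intervals. For $k\ge16$, Theorem~\ref{th:main} follows by taking $s=k$, since $\log(2k)\le\frac54\log k$. For $k\le15$, it follows from~\eqref{eq:swa}.

From now on, $S$ is a non-empty set as in Theorem~\ref{th:strong}, and
\[
t=\lfloor\log s\rfloor,\qquad Q=k^{18},\qquad M=k^{37}.
\]
We need three lemmas. The first is a classical observation of Rogers~\cite{Rog}.

\begin{Lemma}\label{lem:lattice}
For every $\varepsilon>0$, there is a $\frac23\varepsilon$-separated lattice $\Gamma\subset\R^d$ such that every point of $\R^d$ is within distance $\varepsilon$ of $\Gamma$.
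\end{Lemma}

\begin{proof}
By scaling, we may assume that $\varepsilon=3/2$. Take a $1$-separated full-rank lattice $\Gamma$ that is maximal under inclusion. It exists because the covolume of such lattices is bounded from below, and at least halves on passing to a larger lattice. Let $\mu$ be the largest distance of a point from $\Gamma$, attained at $z$. Some $v\in\frac13\Gamma$ is within distance $\mu/3$ of $z$, so $v$ is at distance at least $2\mu/3$ from $\Gamma$. The lattice $\Gamma\cup(\Gamma+v)\cup(\Gamma-v)$ is larger than $\Gamma$, and hence is not $1$-separated. Therefore $2\mu/3<1$.
\end{proof}

The second lemma finds a large subset of $S$ that is organised into nested, well-separated clusters. Clustering by scale also underlies the proof of~\eqref{eq:swa}. The step in which we discard every other scale is the sparse subtree argument of Bartal, Linial, Mendel and Naor~\cite{BLMN}.

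\begin{Lemma}\label{lem:tree}
There is a subset $T\subset S$ with $|S|\le k^{20d}|T|^2$, an integer $0\le L\le2k$, numbers $\Delta_0,\dots,\Delta_L\ge1$, and partitions $\PP_0,\dots,\PP_L$ of $T$ with the following properties. The parts of $\PP_0$ are singletons, $\PP_L=\{T\}$, and for every $m\in[L]$:
\begin{enumerate}
\item[(a)] $\PP_{m-1}$ refines $\PP_m$, and $\Delta_{m-1}\le\Delta_m/Q^2$;
\item[(b)] every part of $\PP_m$ has diameter at most $\Delta_m$;
\item[(c)] points in different parts of $\PP_{m-1}$ are at distance at least $\Delta_m/(2kQ)$.
\end{enumerate}
\end{Lemma}

\begin{proof}
For $l\ge1$, join two points of $S$ if their distance is at most $Q^l$, and let $\CC_l$ be the partition into connected components. These partitions are nested, and $\CC_l=\{S\}$ for large $l$.

We claim that each part of $\CC_l$ has diameter at most $2kQ^l$. Consider a path from $x$ to $y$ in this graph. Along the path, the distance from $x$ starts at $0$ and changes by at most $Q^l$ in each step. Hence $(0,\|x-y\|]$ is covered by the sets $I_i+[-Q^l,0]$. There are at most $k$ of them, each of length at most $2Q^l$, which proves the claim.

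Let $S_1$ contain one point from each part of $\CC_1$. By~\eqref{eq:vol}, we have $|S|\le(1+4kQ)^d|S_1|\le k^{20d}|S_1|$. Say that a subset of $S_1$ \emph{branches at} $l\ge2$ if $\CC_l$ and $\CC_{l-1}$ induce different partitions on it. For $B\in\CC_l$, let $a(B)$ be the largest size of a subset of $B\cap S_1$ that branches only at even numbers, and define $b(B)$ in the same way for odd numbers.

We show by induction on $l$ that $a(B)b(B)\ge|B\cap S_1|$. This is clear for $l=1$. Let $B\in\CC_l$ be the union of $B_1,\dots,B_p\in\CC_{l-1}$. If $l$ is even, then $a(B)\ge\sum_i a(B_i)$ and $b(B)\ge\max_i b(B_i)$, so $a(B)b(B)\ge\sum_i a(B_i)b(B_i)$, as required. The odd case is symmetric.

Thus there is $T\subset S_1$ with $|T|^2\ge|S_1|$ that branches only at numbers $l_1<\dots<l_L$ of one parity. For each $m$, some distance of $S$ lies in $(Q^{l_m-1},Q^{l_m}]$. Each $I_i$ meets at most two of these ranges, so $L\le2k$. If $L=0$, then $T$ is a single point, and we take $\Delta_0=1$. Otherwise, put $\Delta_m=2kQ^{l_m}$ for $m\in[L]$, and $\Delta_0=\Delta_1/Q^2\ge1$. Let $\PP_0$ be the partition of $T$ into singletons, and let $\PP_m$ be induced by $\CC_{l_m}$. Properties (a) and (b) are now immediate. Property (c) holds because $\PP_{m-1}$ is the partition induced by $\CC_{l_m-1}$.
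\end{proof}

The third lemma is a quantitative form of the neighbourliness of the trigonometric moment curve, which goes back to Carath\'eodory and Gale, see~\cite{Gale}. We write $\langle\cdot,\cdot\rangle$ for the standard inner product.

\begin{Lemma}\label{lem:curve}
Let $L\le2k$, and let $\FF$ be a family of at most $2k^2$ pairs $(j,\Lambda)$, where $j\in[L]$, $\Lambda\subset[L]\setminus\{j\}$ and $|\Lambda|\le t$. There are integer vectors $u_1,\dots,u_L\in[-M,M]^{2t+1}$, each with first coordinate $M$, with the following property. For every $(j,\Lambda)\in\FF$, there exist $h\in\R^{2t+1}$ and $g_1,\dots,g_L\in[0,k^2]$ such that
\[
g_j\ge k^{-11},\qquad g_m=0\ \text{ for } m\in\Lambda,\qquad |\langle h,u_m\rangle-Mg_m|\le k^2\ \text{ for all } m\in[L].
\]
\end{Lemma}

\begin{proof}
Choose $z_1,\dots,z_L$ independently and uniformly on the complex unit circle. For $(j,\Lambda)\in\FF$ and $|z|=1$, put
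\[
G_\Lambda(z)=\prod_{m\in\Lambda}|z-z_m|^2=\prod_{m\in\Lambda}\big(2-\overline{z_m}\,z-z_mz^{-1}\big).
\]
Since $|1-e^{i\theta}|\ge2|\theta|/\pi$ on $[-\pi,\pi]$, the expectation of $|z-z_m|^{-1/2}$ is at most $\sqrt2$ for each fixed $z$. Conditioning on $z_j$, we see that the expectation of $G_\Lambda(z_j)^{-1/4}$ is at most $2^{t/2}\le\sqrt k$. We may therefore fix the points $z_m$ so that the sum of $G_\Lambda(z_j)^{-1/4}$ over $\FF$ is at most $2k^{5/2}$. Then $G_\Lambda(z_j)\ge k^{-10}/16\ge k^{-11}$ for every $(j,\Lambda)\in\FF$.

Let
\[
\gamma(z)=(1,\operatorname{Re}z,\operatorname{Im}z,\dots,\operatorname{Re}z^t,\operatorname{Im}z^t),
\]
and obtain $u_m$ by rounding each coordinate of $M\gamma(z_m)$ to a nearest integer. The function $G_\Lambda$ is a real-valued Laurent polynomial of degree at most $t$, and the absolute values of its coefficients sum to at most $4^t\le k^2$. Hence $0\le G_\Lambda\le k^2$, and $G_\Lambda(z)=\langle h,\gamma(z)\rangle$ for a real vector $h$ of $\ell_1$-norm at most $2k^2$. This vector and the numbers $g_m=G_\Lambda(z_m)$ have the required properties.
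\end{proof}

\subsection{Proof of Theorem~\ref{th:strong}}

Take $T$, $L$, $\Delta_m$ and $\PP_m$ from Lemma~\ref{lem:tree}. We may assume that $L\ge1$. We will assign to the points of $T$ pairwise distinct labels, each consisting of $2t+1$ lattice points of bounded norm.

Here is the idea. A label records the position of a point inside each of its clusters, with all scales magnified to the same size and then added up. If two points receive the same label, then the contribution of the scale at which they separate must be cancelled by finer scales. By convexity, a finer scale can contribute substantially to this cancellation only if it offers a nearby pair at a noticeably larger distance. Each time this happens, we can halve the set of distances still available, so it happens at most $t$ times. Lemma~\ref{lem:curve} then allows us to disregard those scales.

\medskip
\noindent\textbf{Groups of intervals.}
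For $0\le m\le L$, join two of the intervals $I_i$ if the distance between them is at most $2\Delta_m$. We call the connected components \emph{$m$-groups}. Every $(m-1)$-group is contained in an $m$-group. The \emph{$m$-group of a pair} of distinct points $p,q\in T$ is the unique $m$-group in which some interval contains $\|p-q\|$. We use two simple facts.
\begin{enumerate}
\item[(G1)] The union of the intervals in an $m$-group has diameter at most $k+2k\Delta_m\le3k\Delta_m$.
\item[(G2)] If $B$ and $B'$ are different parts of $\PP_m$, then all pairs in $B\times B'$ have the same $m$-group, because their distances differ by at most $2\Delta_m$.
\end{enumerate}

Let $N_m(i)$ be the number of intervals in the $m$-group of $I_i$. In analogy with the heavy path decomposition of a tree~\cite{ST}, call $m\in[L]$ \emph{light for $i$} if $N_{m-1}(i)\le N_m(i)/2$. Put
\[
\Lambda(i,j)=\{m\in[j-1]: m\text{ is light for }i\}.
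\]
Since $N_m(i)$ is non-decreasing in $m$, we have $2^{|\Lambda(i,j)|}\le N_{j-1}(i)$. Let $\FF$ consist of the pairs $(j,\Lambda(i,j))$ with $j\in[L]$ and $N_{j-1}(i)\le s$. This family satisfies the hypotheses of Lemma~\ref{lem:curve}, and we fix the resulting vectors $u_1,\dots,u_L$.

\medskip
\noindent\textbf{The labels.}
Let $\Gamma$ be the lattice from Lemma~\ref{lem:lattice} with $\varepsilon=Q^{-2}$. For $m\in[L]$ and each part $B$ of $\PP_{m-1}$, choose a point $b\in B$ and a point of $\Gamma$ within distance $Q^{-2}$ of $b/\Delta_m$. Denote this lattice point by $\pi_m(x)$ for all $x\in B$. Thus $\pi_m$ is constant on the parts of $\PP_{m-1}$, and by (a) and (b),
\begin{equation}\label{eq:round}
\|\pi_m(x)-x/\Delta_m\|\le2Q^{-2}\quad\text{for all }x\in T.
\end{equation}

For $e\in\R^d$ and $u=(u^0,\dots,u^{2t})\in\R^{2t+1}$, write $e\otimes u=(u^0e,\dots,u^{2t}e)\in(\R^d)^{2t+1}$. Let $V_m$ be the linear subspace $\{e\otimes u_m:e\in\R^d\}$.

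We define maps $\sigma_m:T\to\Gamma^{2t+1}$ recursively, starting with $\sigma_0=0$. Given $\sigma_{m-1}$, call two points $x,x'\in T$ \emph{$m$-equivalent} if they lie in the same part of $\PP_m$ and $\sigma_{m-1}(x)-\sigma_{m-1}(x')\in V_m$. Choose one point from each equivalence class, and let $c_m(x)$ be the point chosen from the class of $x$. Set
\begin{equation}\label{eq:label}
w_m(x)=\pi_m(x)-\pi_m(c_m(x)),\qquad \sigma_m(x)=\sigma_{m-1}(x)+w_m(x)\otimes u_m.
\end{equation}
As in a Feistel network~\cite{Fei}, the old label affects the added term only through its class modulo $V_m$, and the update leaves this class unchanged.

By (b) and~\eqref{eq:round}, we have $\|w_m(x)\|\le1+4Q^{-2}\le2$. Consequently,
\begin{equation}\label{eq:size}
\text{each of the $2t+1$ components of $\sigma_m(x)$ has norm at most }2LM\le4kM.
\end{equation}

\begin{Proposition}\label{prop:inj}
For every $0\le j\le L$, the map $\sigma_j$ is injective on each part of $\PP_j$.
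\end{Proposition}

\begin{proof}
We use induction on $j$, the case $j=0$ being trivial. Suppose that distinct points $x,y$ lie in one part of $\PP_j$ and that $\sigma_j(x)=\sigma_j(y)$. By~\eqref{eq:label}, they are $j$-equivalent, so $c_j(x)=c_j(y)$. Hence
\begin{equation}\label{eq:collision}
\sigma_{j-1}(x)-\sigma_{j-1}(y)+e_j\otimes u_j=0,\qquad\text{where }e_j=\pi_j(x)-\pi_j(y).
\end{equation}
If $x$ and $y$ were in the same part of $\PP_{j-1}$, we would have $e_j=0$, contradicting the induction hypothesis. So they lie in different parts of $\PP_{j-1}$.

\smallskip
\emph{Step 1: descending through the scales.}
We construct pairs $(x_m,y_m)$ for $m=j-1,\dots,0$, beginning with $(x_{j-1},y_{j-1})=(x,y)$. At each stage, $x_{m-1}$ will be $m$-equivalent to $x_m$, and $y_{m-1}$ will be $m$-equivalent to $y_m$. In particular, $x_m$ and $y_m$ will stay in the parts of $\PP_{j-1}$ containing $x$ and $y$, respectively.

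Given $(x_m,y_m)$ with $m\ge1$, call $m$ \emph{calm} if
\begin{equation}\label{eq:calm}
\max\big\{\|c_m(x_m)-y_m\|,\ \|x_m-c_m(y_m)\|\big\}\le\|x_m-y_m\|+3k\Delta_{m-1}.
\end{equation}
In this case, put $(x_{m-1},y_{m-1})=(x_m,y_m)$.

Otherwise, call $m$ \emph{critical}. Then one of the pairs $(c_m(x_m),y_m)$ and $(x_m,c_m(y_m))$ has distance exceeding $\|x_m-y_m\|+3k\Delta_{m-1}$. By (G1), this pair and $(x_m,y_m)$ have different $(m-1)$-groups. By (G2), they have the same $m$-group. So one of the two pairs has an $(m-1)$-group containing at most half of the intervals of their common $m$-group. Let $(x_{m-1},y_{m-1})$ be such a pair.

For all $0\le m\le j-1$, the points $x_0$ and $x_m$ lie in one part of $\PP_m$, and so do $y_0$ and $y_m$. By (G2), the pairs $(x_0,y_0)$ and $(x_m,y_m)$ therefore have the same $m$-group. Put $\rho=\|x_0-y_0\|$, and choose $i$ with $\rho\in I_i$. It follows that
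\begin{equation}\label{eq:light}
\text{every critical $m$ belongs to }\Lambda(i,j).
\end{equation}

Property (c) gives $\rho\ge\Delta_j/(2kQ)$. By (G1) and (a), all intervals in the $(j-1)$-group of $I_i$ are contained in the ball around $\rho$ of radius
\[
3k\Delta_{j-1}\le 3k\Delta_j/Q^2\le 6k^2\rho/Q\le\rho/3.
\]
They are thus contained in $[2\rho/3,4\rho/3]$. Hence $N_{j-1}(i)\le s$, and $(j,\Lambda(i,j))\in\FF$.

\smallskip
\emph{Step 2: a linear relation.}
Put $D_m=\sigma_m(x_m)-\sigma_m(y_m)$ for $0\le m\le j-1$, so that $D_0=0$. By~\eqref{eq:label} and the $m$-equivalences in Step~1, we have $D_m-D_{m-1}\in V_m$ for $m\in[j-1]$. Write
\[
D_m-D_{m-1}=e_m\otimes u_m.
\]
If $m$ is calm, then $e_m=w_m(x_m)-w_m(y_m)$. For every $m\in[j-1]$, comparing first components and using~\eqref{eq:size} gives $M\|e_m\|\le16kM$. Also $\|e_j\|\le2$, by (b) and~\eqref{eq:round}. Summing over $m$ and using~\eqref{eq:collision}, we obtain
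\begin{equation}\label{eq:relation}
\sum_{m=1}^{j}e_m\otimes u_m=0,\qquad\sum_{m=1}^{j}\|e_m\|\le32k^2.
\end{equation}

\smallskip
\emph{Step 3: a supporting functional.}
Choose a linear functional $\varphi$ on $\R^d$ such that $|\varphi(v)|\le\|v\|$ for all $v$, and $\varphi(x_0-y_0)=\rho$. Since $e_j=\pi_j(x_0)-\pi_j(y_0)$, inequality~\eqref{eq:round} gives
\begin{equation}\label{eq:top}
\varphi(e_j)\ge\frac{\rho}{\Delta_j}-\frac4{Q^2}\ge\frac1{2kQ}-\frac4{Q^2}\ge\frac1{4kQ}.
\end{equation}

Now let $m$ be calm, and write $x^*=c_m(x_m)$ and $y^*=c_m(y_m)$. As $x_m=x_{m-1}$ and $y_m=y_{m-1}$, the points $x_0,x_m$ lie in one part of $\PP_{m-1}$, and so do $y_0,y_m$. Thus $\|x_0-x_m\|$ and $\|y_0-y_m\|$ are at most $\Delta_{m-1}$. Using~\eqref{eq:calm}, we get
\begin{align*}
\varphi(x_0-x^*)&=\rho-\varphi(x^*-y_0)\ge\|x_0-y_0\|-\|x^*-y_0\|\\
&\ge\|x_m-y_m\|-\|x^*-y_m\|-3\Delta_{m-1}\ge-(3k+3)\Delta_{m-1}.
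\end{align*}
In the same way, $\varphi(y^*-y_0)=\rho-\varphi(x_0-y^*)\ge-(3k+3)\Delta_{m-1}$. Moreover,
\[
e_m=\pi_m(x_0)-\pi_m(x^*)+\pi_m(y^*)-\pi_m(y_0).
\]
By~\eqref{eq:round} and (a), it follows that
\begin{equation}\label{eq:fine}
\varphi(e_m)\ge-(6k+6)\frac{\Delta_{m-1}}{\Delta_m}-\frac8{Q^2}\ge-\frac{8k}{Q^2}\qquad\text{for every calm }m.
\end{equation}

\smallskip
\emph{Step 4: the contradiction.}
Take $h$ and $g_1,\dots,g_L$ from Lemma~\ref{lem:curve} for the pair $(j,\Lambda(i,j))$. By~\eqref{eq:light}, we have $g_m=0$ for every critical $m$. Combining~\eqref{eq:top} and~\eqref{eq:fine} with $Q=k^{18}$ and $k\ge16$ yields
\[
\sum_{m=1}^{j}\varphi(e_m)g_m\ge\frac{k^{-11}}{4kQ}-2k\cdot\frac{8k}{Q^2}\cdot k^2=\frac{k^{-30}}4-16k^{-32}\ge k^{-31}.
\]
On the other hand, applying $\varphi$ to each component in~\eqref{eq:relation} shows that $\sum_{m=1}^j\varphi(e_m)u_m=0$. Therefore
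\[
0=\sum_{m=1}^{j}\varphi(e_m)\langle h,u_m\rangle\ge M\sum_{m=1}^{j}\varphi(e_m)g_m-k^2\sum_{m=1}^{j}\|e_m\|\ge k^6-32k^4>0.
\]
This contradiction proves the proposition.
\end{proof}

It remains to count the labels. Since $\PP_L=\{T\}$, the map $\sigma_L$ is injective on $T$. By~\eqref{eq:size}, each component of $\sigma_L(x)$ is a point of $\Gamma$ of norm at most $4k^{38}$. The lattice $\Gamma$ is $\frac23k^{-36}$-separated, so by~\eqref{eq:vol} there are at most $(1+12k^{74})^d\le k^{75d}$ such points. Hence $|T|\le k^{75d(2t+1)}$, and
\[
|S|\le k^{20d}|T|^2\le k^{d(300t+170)}\le k^{300\,d\log(2s)}.
\]
This completes the proof of Theorem~\ref{th:strong}. \qed

\section{Concluding remarks, open problems}\label{sec:conc}

\noindent\textbf{The remaining logarithm.}
Swanepoel's conjecture remains open, and so does the weaker statement that $f(d,k)\le(k+1)^{O(d)}$ with an absolute implied constant. Our labels have $2t+1$ components, so that up to $t$ critical scales can be disregarded, and each component takes up to $k^{O(d)}$ values. Some dependence on $t$ is necessary. For example, with the maximum norm and a small $\varepsilon>0$, the set
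\[
\{0,1\}^d+\varepsilon\{0,1\}^d+\dots+\varepsilon^{p-1}\{0,1\}^d
\]
has $2^{pd}$ points and fewer than $3^p$ distances. What is unclear is whether the costs of $t$ and of the number of scales must multiply, as they do in our proof, or can be made to add. In the latter case, one would obtain $k^{O(d)}$ for all $k\ge2$.

\medskip
\noindent\textbf{Distances from a single point.}
In the plane, and for the maximum norm, Swanepoel~\cite{Swa99} showed that among any $n$ points there is one with at least $\lceil n^{1/d}\rceil-1$ distinct distances to the others. Our argument does not give such a point, because the descent in Step~1 may move either member of the pair. Is it true in every Minkowski space that some point of an $n$-point set determines $2^{\Omega(\sqrt{(\log n)/d})}-1$ distinct distances, with an absolute implied constant?

\end{document}
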